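\documentclass[11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{defi}[thm]{Definition}
\newtheorem{qu}[thm]{Question}
\newtheorem{claim}{Claim}
\newenvironment{claimproof}{\begin{proof}[Proof of Claim~\theclaim]\renewcommand{\qedsymbol}{$\blacktriangleleft$}}{\end{proof}}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\QQb}{\overline{\mathbb Q}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\diag}{diag}

\title{A Characterization for Spectral Positivity\\ of Noncommutative Polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

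\begin{document}
\maketitle

\begin{abstract}
Garbe and Wei proved that a word in matrices and their transposes always has nonnegative eigenvalues exactly when it is a cyclic shift of a word $LL^T$. They asked for a characterization, a decision procedure and an algebraic certificate for arbitrary polynomials. We provide all three. A noncommutative polynomial $p$ has nonnegative spectrum under every matrix substitution if and only if $ps$ is a sum of Hermitian squares for some nonzero sum of Hermitian squares $s$. It always has real spectrum if and only if $ps$ is self-adjoint for some such $s$. Variables may also be restricted to be symmetric or positive semidefinite. If $p$ has degree $d$, one can take $\deg s\le (d-1)(2d-1)$, and in this generality the bound is attained for every $d$.

The spectral and trace characterizations of words follow as corollaries. For words in arbitrary or positive semidefinite matrices we also show that the spectral conditions need only be tested on complex $4\times4$ or real $8\times 8$ matrices, whatever the length of the word.
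\end{abstract}

\section{Introduction}

Artin's solution of Hilbert's 17th problem expresses every nonnegative real polynomial as a quotient of two sums of squares, and the denominator cannot in general be omitted. For noncommuting variables, Helton~\cite{Hel} and McCullough~\cite{McC} showed that it can: a polynomial whose matrix values are all positive semidefinite is a sum of Hermitian squares. This theorem has been extended to convex domains~\cite{HKM} and to rational functions (see~\cite{JKV} for recent work). All these results concern self-adjoint values. They do not apply to $XX^TYY^T$, whose values have nonnegative eigenvalues but are rarely symmetric.

For monomials, this weaker kind of positivity was recently understood by Garbe and Wei~\cite{GW}. Their main theorem says that a word in real matrices and their transposes always has real spectrum, always has nonnegative spectrum, or always has nonnegative trace, in each case exactly when it is a cyclic shift of some $LL^T$. They deduced the conjecture of Hillar and Johnson~\cite{HJ} on words in positive definite matrices. Their proof encodes the cyclic order of the letters in a graph, and so is tied to a single word. They closed with the following problem.

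\begin{quote}
\textbf{Main Question} ($\star$). Which noncommutative polynomials have spectrum in $[0,\infty)$ under all real matrix substitutions? Is the property decidable, and does it have a certificate comparable to Helton's?
\end{quote}

The obvious examples come from a classical observation.

\begin{fact}\label{fact:product}
Let $S,T$ be self-adjoint matrices or bounded operators with $S\succeq0$. Then $ST$ and $TS$ have the same nonzero spectrum as $S^{1/2}TS^{1/2}$. Hence their spectra are real, and nonnegative if $T\succeq0$.
\end{fact}

Thus a product of two sums of Hermitian squares has nonnegative spectrum. There are further examples. For symmetric variables $x,y$, put $g=1+x^2y^2$. Then
\begin{equation}\label{eq:example}
p=x^2y^4+y^2\qquad\text{satisfies}\qquad p\cdot gg^T=g\,(y^2+y^2x^2y^2)\,g^T .
\end{equation}
So $p$ is a \emph{quotient} of two sums of Hermitian squares, and its spectrum is nonnegative by Fact~\ref{fact:product} and continuity. It is not a product of two such sums, even after a constant is subtracted (Proposition~\ref{prop:sharp}). We answer ($\star$) by showing that quotients account for all examples, as they do in Artin's theorem.

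A second issue is the size of the matrices. The theorems of~\cite{GW} assume positivity in every dimension, whereas the counterexamples for short words in~\cite{HJ} have size three. We show that, for the spectral conditions and for the complex trace, one fixed size detects all bad words. This is related to the open problem of whether traces in a fixed dimension separate the conjugacy classes of a free group; see~\cite{LLM} and~\cite[Problem~10.9]{Kap}.

Apart from~\cite{GW}, the closest earlier result is a theorem of Vol\v ci\v c~\cite{Vol}, developed further by Shamovich and Vol\v ci\v c~\cite{SV}: two polynomials $f,g$ that always have the same eigenvalues satisfy $fa=ag$ for some $a\neq0$. Applied to a polynomial with real spectrum and its adjoint, it gives an intertwiner $a$, which may be indefinite. Our main work is to make the intertwiner positive and to bound its degree.

\section{Main Results}

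Fix finitely many variables, each declared to be \emph{arbitrary}, \emph{symmetric} or \emph{positive}. An arbitrary variable $x$ contributes two \emph{letters} $x$ and $x^*$. Any other variable contributes one letter $x=x^*$. For $\FF\in\{\RR,\CC\}$, let $\FF\langle X\rangle$ be the free algebra on the letters, with the conjugate-linear, order-reversing involution $*$. Over $\RR$ this is the formal transpose. We call $f$ \emph{self-adjoint} if $f=f^*$.

A \emph{tuple} $A$ of size $n$ assigns an $n\times n$ matrix $A_x$ to every letter $x$. It is \emph{admissible} if $A_{x^*}=A_x^*$ for all $x$, and $A_x\succeq0$ for all positive variables $x$.

\begin{defi}
A polynomial $p\in\FF\langle X\rangle$ is \textbf{real-eigenvalued}, \textbf{spectrally nonnegative}, or \textbf{trace nonnegative} if every admissible tuple $A$ with entries in $\FF$ satisfies $\spec p(A)\subseteq\RR$, $\spec p(A)\subseteq[0,\infty)$, or $\tr p(A)\ge0$, respectively.

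We write $\Sigma$ for the set of finite sums of terms $gg^*$ and $gxg^*$, where $g\in\FF\langle X\rangle$ and $x$ is a positive variable.
\end{defi}

The names of the three properties are those of~\cite{GW}. If there are no positive variables, $\Sigma$ consists of the sums of Hermitian squares.

\subsection{Characterizations for Arbitrary Polynomials}

\begin{thm}\label{thm:main}
Let $p\in\FF\langle X\rangle$ have degree $d\ge1$.
\begin{enumerate}
\item $p$ is real-eigenvalued if and only if $ps$ is self-adjoint for some nonzero $s\in\Sigma$.
\item $p$ is spectrally nonnegative if and only if $ps\in\Sigma$ for some nonzero $s\in\Sigma$.
\end{enumerate}
In both cases $s$ can be chosen with $\deg s\le(d-1)(2d-1)$.
\end{thm}

The Main Question is the case where $\FF=\RR$ and all variables are arbitrary. We call a nonzero $s\in\Sigma$ with $ps=sp^*$ a \emph{certificate} for $p$. Certificates of quadratic degree cannot be avoided.

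\begin{prop}\label{prop:sharp}
For every $d\geq2$ there is a real-eigenvalued polynomial of degree $d$, in one symmetric and one positive variable, with no certificate of degree less than $(d-1)(2d-1)$. For every odd $d\ge3$ there is one in two symmetric variables, and one in two arbitrary variables, with no certificate of degree less than $(d-1)^2$. The polynomial in~\eqref{eq:example} is not of the form $\lambda+s_1s_2$ with $\lambda\in\RR$ and $s_1,s_2\in\Sigma$.
\end{prop}

\subsection{Characterizations for Homogeneous Polynomials and Words}

In the homogeneous case quotients can be replaced by products.

\begin{coro}\label{cor:hom}
A nonconstant homogeneous polynomial is real-eigenvalued if and only if it is a product of two self-adjoint homogeneous polynomials, at least one of which lies in $\Sigma$. It is spectrally nonnegative if and only if both factors can be taken in $\Sigma$.
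\end{coro}

Call a word a \emph{square} if it is $LL^*$ or $LxL^*$, where $L$ is a possibly empty word and $x$ is a positive variable. Specializing to words gives a new proof of the following.

\begin{coro}[cf.~\cite{GW}]\label{cor:words}
A word is real-eigenvalued if and only if it is a product of two self-adjoint words, at least one of which is a square. It is spectrally nonnegative if and only if it is trace nonnegative, and if and only if it is a product of two squares.
\end{coro}

Without positive variables, the products of two squares are exactly the cyclic shifts of words $LL^*$. With only positive variables, they are the products of two palindromes. So Corollary~\ref{cor:words} contains the main theorem of~\cite{GW} and its versions for symmetric and positive semidefinite matrices. The trace condition has no counterpart in Theorem~\ref{thm:main}, as $x-x^T$ shows.

Our second theorem removes the quantifier over the dimension.

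\begin{thm}\label{thm:size}
Let $w$ be a word in arbitrary and positive variables. The following are equivalent.
\begin{enumerate}
\item $w$ is a product of two squares.
\item $w(A)$ has real eigenvalues for all admissible complex tuples of size $4$.
\item $w(A)$ has real eigenvalues for all admissible real tuples of size $8$.
\item $w(A)$ has real trace for all admissible complex tuples of size $6$.
\end{enumerate}
\end{thm}

Every word in two positive definite $2\times2$ matrices has positive eigenvalues~\cite{HJ}. Hence the optimal size in Item~2 is $3$ or $4$.

\subsection{Decidability and Operators}

\begin{coro}\label{cor:decide}
For a polynomial with rational coefficients, real-eigenvaluedness and spectral nonnegativity are each equivalent to the feasibility of one explicit semidefinite program. In particular, both are decidable.
\end{coro}

\begin{coro}\label{cor:op}
If $p$ is real-eigenvalued (resp.\ spectrally nonnegative), then $p(T)$ has real (resp.\ nonnegative) spectrum for every admissible tuple $T$ of bounded operators on a complex Hilbert space.
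\end{coro}

\subsection{Proof Sketch and Connection to Indefinite Inner Products}

We first write $p=f(h)$, where $h$ is real-eigenvalued and cannot be decomposed further. Vol\v ci\v c's theorem gives a self-adjoint $a\ne0$ with $ha=ah^*$. The Hermitian form $a(A)$ then attaches a sign to each eigenvalue of a generic $h(A)$.

It is a principle of Krein that a collision of eigenvalues with opposite signs can be perturbed into a nonreal pair; see~\cite{GLR}. Direct sums let us create such collisions. The difficulty is that we may perturb only the tuple $A$, and not the matrix $h(A)$ itself. We overcome it by using the irreducibility of $h-\mu$ for almost all $\mu$. It follows that the sign depends only on the eigenvalue and not on the tuple. It can therefore be cancelled by a univariate polynomial $q$, and $s=q(h)a$ is a certificate. The degrees of $q$ and $a$ are bounded by counting overlaps between leading terms.

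\section{Preliminaries}

\subsection{Notation and generic tuples}

We write $R=\CC\langle X\rangle$, and $g_w$ for the coefficient of a word $w$ in $g\in R$. As in~\cite{GW}, replacing each $U+iV$ by $\left(\begin{smallmatrix}U&-V\\V&U\end{smallmatrix}\right)$ turns a complex admissible tuple $A$ into a real one of twice the size. There a real polynomial $p$ has spectrum $\spec p(A)\cup\overline{\spec p(A)}$. So the two spectral properties do not depend on $\FF$. Matrices are complex from now on unless stated otherwise.

Let $\cH_n$ be the real vector space of tuples of size $n$ with $A_{x^*}=A_x^*$. Let $\cD_n\subseteq\cH_n$ be the open convex set on which the positive variables are positive definite. Every tuple is uniquely $A+iB$ with $A,B\in\cH_n$. Hence a nonzero holomorphic function on a ball of tuples cannot vanish on a nonempty open subset of $\cH_n$. A statement holds for \emph{generic} $A\in\cD_n$ if it holds off the zero set of a nonzero polynomial. Such $A$ are dense among the admissible tuples.

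Every admissible tuple is a direct summand of one of any larger size. Thus, to show that $g(A)$ is always positive semidefinite, or always has spectrum in a given closed set, it suffices to treat generic tuples of large prime size. We use this without further comment.

\begin{lem}\label{lem:generic}
Let $0\ne g\in R$ and $n\ge\deg g$. Then $g(A)$ is invertible for generic $A\in\cD_n$. If $n>\deg g\geq1$ and $n$ is prime, then $g(A)$ generically has $n$ distinct eigenvalues.
\end{lem}

\begin{proof}
Let $e=\deg g\ge1$ and let $\hat g$ be the part of degree $e$. Let $Z_x$ send the basis vector $\epsilon_i$ to $z_{x,i}\epsilon_{i+1}$, with indices modulo $n$. Then $\hat g(Z)\epsilon_i=c_i\epsilon_{i+e}$, and distinct words contribute distinct monomials in the $z_{x,j}$ to $c_i$. So we can arrange that $c=\prod_i c_i\ne0$. Now $\hat g(Z)$ is invertible, and if $n>e$ is prime its characteristic polynomial is $t^n-c$. Since $\tau^{-e}g(\tau Z)\to\hat g(Z)$ as $\tau\to\infty$, the relevant determinant and discriminant do not vanish identically.
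\end{proof}

\subsection{Sums of squares}

The next theorem is due to Helton, McCullough and Klep~\cite{Hel,McC,HKM}. We recall the standard proof because we mix three kinds of variables.

\begin{thm}\label{thm:sos}
Let $s\in\FF\langle X\rangle$ have degree at most $2k+1$. If $s(A)\succeq0$ for all admissible $A$, then $s\in\Sigma$, with a representation in which every $g$ has degree at most $k$.
\end{thm}

\begin{proof}
Taking real parts of coefficients, we may assume $\FF=\CC$. By Lemma~\ref{lem:generic}, $s=s^*$. Let $\Sigma_k$ be the convex cone generated by the terms $g^*xg$, where $g\ne0$, $\deg g\le k$, and $x$ is $1$ or a positive variable. By Lemma~\ref{lem:generic} and direct sums, there is a tuple $B$ in some $\cD_n$ at which no such $g$ vanishes. The functional $\Lambda_0(f)=\tr f(B)$ is strictly positive on the generators. So $\Sigma_k$ has a compact base and is closed.

If $s\notin\Sigma_k$, separation gives a linear functional $\Lambda$, real on self-adjoint elements, with $\Lambda\ge0$ on $\Sigma_k$ and $\Lambda(s)<0$. After adding a small multiple of $\Lambda_0$, the formula $\langle f,g\rangle=\Lambda(g^*f)$ is an inner product on polynomials of degree at most $k$. The operators defined by $\langle A_xf,g\rangle=\Lambda(g^*xf)$ form an admissible tuple, and $w(A)1=w$ for words of length at most $k$. Hence $\langle s(A)1,1\rangle=\Lambda(s)<0$, a contradiction.
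\end{proof}

\subsection{Factorization in the free algebra}

A nonconstant $h\in R$ is \emph{irreducible} if it is not a product of two nonconstant polynomials. It is \emph{noncomposite} if it is not of the form $f(g)$ with $g\in R$, $f\in\CC[t]$ and $\deg f\ge2$. The following results do not involve the involution.

\begin{thm}\label{thm:free}\leavevmode
\begin{enumerate}
\item[(a)] \textup{\cite[Theorem~5.3]{Ber}} The centralizer of a nonconstant element of $R$ is $\CC[h]$ for some $h$, which is then noncomposite. In particular, a noncomposite $h$ has centralizer $\CC[h]$.
\item[(b)] \textup{\cite[Theorem~3.2]{Vol}} If $h$ is noncomposite, then $h-\mu$ is irreducible for all but finitely many $\mu\in\CC$.
\item[(c)] \textup{\cite[Corollary~4.4]{Vol}} If $f(Z)$ and $g(Z)$ have the same eigenvalues for all tuples $Z$, then $fa=ag$ for some nonzero $a\in R$.
\item[(d)] \textup{\cite[Lemma~2.2]{HKV}} A $2\times2$ matrix over $R$ that is not a column times a row is invertible at generic tuples of every large size.
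\end{enumerate}
\end{thm}

If $p$ is real-eigenvalued, then $p$ and $p^*$ have the same characteristic polynomial on $\cD_n$, and hence on all tuples. By~(c), there are then nonzero $a,b\in R$ with
\begin{equation}\label{eq:intertwine}
pa=ap^*,\qquad p^*b=bp .
\end{equation}

Give positive real weights to a basis of the linear forms in the letters. This defines a degree $\delta$ on $R$. Let $\hat f$ be the leading homogeneous part of $f$, and let $R_{<D}=\{f:\delta(f)<D\}$. We need the following standard property; see~\cite{Cohn}.

\begin{fact}\label{fact:levi}
If $uv=u'v'$ for nonzero homogeneous polynomials with $\delta(u)\le\delta(u')$, then $u'=uz$ and $v=zv'$ for some homogeneous $z$.
\end{fact}

To see this, pick a word occurring in $v'$, keep the terms on both sides that end in it, and cancel it. This works over $\RR$ as well. Consequently, modulo scalars, the nonzero homogeneous polynomials form a free monoid. We call its generators \emph{atoms} and its elements \emph{strings}.

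\subsection{Perturbation of eigenvalues}

Let $A,C$ be tuples of sizes $n,m$, and let $H$ assign an $n\times m$ matrix to each letter. Then
\begin{equation}\label{eq:delta}
g\begin{pmatrix}A&H\\0&C\end{pmatrix}=\begin{pmatrix}g(A)&\Delta g(A,C)[H]\\0&g(C)\end{pmatrix},\qquad
\Delta g(A,C)[H]=\sum_{u,x,w}g_{uxw}\,u(A)H_x\,w(C),
\end{equation}
where $u,w$ run over words and $x$ over letters. The same expression gives each block of the first-order term when a block diagonal tuple is perturbed.

\begin{fact}\label{fact:perturb}
Let $M(t)=M_0+tM_1+\cdots$ be a matrix polynomial, and let $\mu$ be a semisimple eigenvalue of $M_0$ of multiplicity $m$. Let the rows of $\Phi$ and the columns of $\Psi$ be bases of its left and right eigenspaces, with $\Phi\Psi=I$. Then, locally uniformly in $\theta\in\CC$,
\[
\det\big((\mu+t\theta)I-M(t)\big)=\kappa\, t^m\det(\theta I-\Phi M_1\Psi)+O(t^{m+1}),
\]
where $\kappa$ is the product of $\mu-\lambda$ over the other eigenvalues $\lambda$ of $M_0$. In particular, if $M(t)$ has real spectrum for all small real $t$, then so does $\Phi M_1\Psi$.
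\end{fact}

The expansion is a Schur complement computation in a basis that splits off the $\mu$-eigenspace. The last sentence follows from Hurwitz's theorem.

\section{Intertwiners of small degree}

For strings $P,Q$, an \emph{overlap} of $(P,Q)$ is a nonempty string that is both a suffix of $P$ and a prefix of $Q$. Let $o(P,Q)$ be the number of overlaps. The first lemma uses the leading-term division underlying Cohn's weak algorithm~\cite{Cohn}.

\begin{lem}\label{lem:overlap}
Let $\delta(f)=\delta(g)=D>0$. Put $W(f,g)=\{c\in R: cg\in fR+R_{<D}\}$ and $V(f,g)=W(f,g)\cap R_{<D}$. Then $W(f,g)=fR\oplus V(f,g)$ and $\dim V(f,g)\le o(\hat f,\hat g)$.
\end{lem}

\begin{proof}
Every nonzero $c\in W(f,g)$ satisfies $\hat c\hat g=\hat fv$ for some homogeneous $v$. If $\delta(c)\ge D$, then $\hat c=\hat fz$ by Fact~\ref{fact:levi}, and $c-fz\in W(f,g)$ has smaller degree. Repeating this gives the decomposition. If $\delta(c)<D$, then $\hat f=\hat cz$ and $\hat g=zv$, so $z$ is an overlap. It determines $\hat c$ up to a scalar, which gives the dimension bound.
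\end{proof}

\begin{prop}\label{prop:degree}
Let $h$ be noncomposite of degree $d$ and let $g\in R$. Suppose that $ha=ag$ and $gb=bh$, where $a$ and $b$ are nonzero solutions of least degree. Then $ab=\phi(h)$ and $ba=\phi(g)$ for a nonzero $\phi\in\CC[t]$, and
\[
\deg\phi\le d-1,\qquad \deg a\le(d-1)^2 .
\]
\end{prop}

\begin{proof}
The product $ab$ commutes with $h$, so $ab=\phi(h)$. Cancelling $a$ in $aba=\phi(h)a=a\phi(g)$ gives $ba=\phi(g)$. For any choice of weights, with $D=\delta(h)=\delta(g)$, we have
\begin{equation}\label{eq:degsum}
\delta(a)+\delta(b)=D\deg\phi .
\end{equation}
The same relation holds for any other pair of nonzero solutions. So $a$ and $b$ have least degree for every choice of weights. Put $P=\hat h$, $Q=\hat g$, $m=\lfloor\delta(a)/D\rfloor$ and $m'=\lfloor\delta(b)/D\rfloor$.

\begin{claim}\label{clm:m}
We have $m+1\le o(P,Q)$ and $m'+1\le o(Q,P)$.
\end{claim}

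\begin{claimproof}
The two statements have the same proof. Write $e(c)=cg-hc$ and $a_0=a$. If $e(a_j)\in R_{<D}$, then $a_j\in W(h,g)$, so $a_j=r_j+ha_{j+1}$ with $r_j\in V(h,g)$. Then
\[
e(r_j)=e(a_j)-h\,e(a_{j+1}).
\]
As $\delta(e(r_j))<2D$, we get $e(a_{j+1})\in R_{<D}$ and can continue. We have $\delta(a_j)=\delta(a)-jD$ for $j\le m$, and $a_{m+1}=0$. By the minimality of $a$, the elements $e(a_1),\dots,e(a_m)$ are linearly independent.

Suppose $\sum_{j=0}^m c_jr_j=0$. Then $\sum c_je(a_j)=h\sum c_je(a_{j+1})$. The left side lies in $R_{<D}$, so both sides vanish. Hence $c_0=\dots=c_{m-1}=0$, and $c_m=0$ because $r_m=a_m\ne0$. Thus $\dim V(h,g)\ge m+1$, and Lemma~\ref{lem:overlap} applies.
\end{claimproof}

\begin{claim}\label{clm:weights}
If $d\ge2$, the weights can be chosen so that $P$ has ordinary degree $d$ and is not a scalar multiple of a power of a linear form.
\end{claim}

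\begin{claimproof}
Equal weights work unless the top part of $h$ is $cy^d$ for a linear form $y$. In that case extend $y$ to a basis. Give $y$ weight $1$ and the other basis elements weight $\omega$. Since $h$ is noncomposite, $h\notin\CC[y]$. So there is a least $\omega>1$ at which a second word of $h$ reaches weight $d$. Then $P$ contains $y^d$ and another word. A homogeneous linear form involving $y$ is a multiple of $y$, so $P$ is as required.
\end{claimproof}

Fix such weights, or equal weights if $d=1$. Since $P\hat a=\hat aQ$, the strings $P$ and $Q$ are cyclic shifts of each other. Write $P=P_0^k$ and $Q=Q_0^k$, where $P_0,Q_0$ consist of $n$ atoms and are not proper powers. Then $kn\le d$, and $2k\le d$ if $d\ge2$. Let $\rho\in\{0,\dots,n-1\}$ be the unique number such that moving the last $\rho$ atoms of $P_0$ to the front gives $Q_0$.

An overlap of $(P,Q)$ of length at least $n$ has length $\equiv\rho\pmod n$, and one of $(Q,P)$ has length $\equiv-\rho$. These residue classes account for at most $2k$ overlaps in total. All other overlaps are shorter than $n$. For $i\in\{1,\dots,n-1\}\setminus\{\rho\}$, there cannot be both an overlap of $(P,Q)$ of length $i$ and one of $(Q,P)$ of length $n-i$, since together they would force $i=\rho$. So the number $N=o(P,Q)+o(Q,P)$ satisfies
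\[
N\le 2k+n-2\quad\text{if }\rho\ne0,\qquad N\le 2k+n-1\quad\text{if }\rho=0 .
\]
By~\eqref{eq:degsum} and Claim~\ref{clm:m}, we have $\deg\phi\le m+m'+1\le N-1$. There are four cases.
\begin{itemize}
\item If $\rho\ne0$, then $n\ge2$ and $N\le2k+n-2\le kn\le d$.
\item If $\rho=0$, $k\ge2$ and $n\ge3$, then $N\le2k+n-1\le kn\le d$.
\item If $\rho=0$, $k\ge2$ and $n\le2$, then $N=2o(P,P)$ is even, so $N\le2k\le d$.
\item If $\rho=0$ and $k=1$, then $\hat a$ and $\hat b$ commute with $P=P_0$ and are therefore powers of it. Hence $\deg\phi=m+m'\le N-2\le n-1$.
\end{itemize}
In every case $\deg\phi\le d-1$.

Finally, return to equal weights. If $b$ is constant, then $g=h$ and $a$ is constant. Otherwise all powers of $g$ lie in $W(b,b)$, because $g^jb=bh^j$. Suppose $\psi(g)=bc$ with $0\neq\psi\in\CC[t]$. Then $bhc=gbc=bcg$, so $hc=cg$. The minimality of $a$ gives $\deg\psi\ge\deg\phi$. Therefore $\deg\phi\le\dim W(b,b)/bR\le\deg b$ by Lemma~\ref{lem:overlap}, and
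\[
\deg a=d\deg\phi-\deg b\le(d-1)\deg\phi\le(d-1)^2 .\qedhere
\]
\end{proof}

\section{Set-up of the Main Proof}\label{sec:setup}

\subsection{Reduction to noncomposite polynomials}

\begin{lem}\label{lem:reduce}
Every nonconstant real-eigenvalued $p\in R$ equals $f(h)$, where $f\in\RR[t]$ and $h$ is noncomposite and real-eigenvalued.
\end{lem}

\begin{proof}
Let $\CC[h]$ be the centralizer of $p$, write $p=f(h)$, and take $a,b$ as in~\eqref{eq:intertwine}. For each $j\ge0$ the element $a(h^*)^jb$ commutes with $p$. So it equals $\phi_j(h)$ for some $\phi_j\in\CC[t]$.

Let $A$ be generic of large prime size, so that $p(A)$ has simple spectrum and $a(A),b(A)$ are invertible. Let $h(A)v=\nu v$ with $v\ne0$. Then $\mu=f(\nu)$ is real, and $b(A)v$ spans the $\mu$-eigenspace of $p(A)^*$. An eigenvector of $h(A)^*$ for $\bar\nu$ lies in the same eigenspace, since $\overline{f(\nu)}=\mu$. Hence $h(A)^*b(A)v=\bar\nu\, b(A)v$, and
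\[
\phi_j(\nu)=\bar\nu^{\,j}\phi_0(\nu),\qquad \phi_0(\nu)\ne0 .
\]
Infinitely many $\nu$ arise in this way, because by Lemma~\ref{lem:generic} a generic $h(A)$ avoids any given finite set of eigenvalues.

So $\psi=\phi_1/\phi_0$ satisfies $\psi^j\phi_0=\phi_j$ for all $j$, which forces $\psi$ to be a polynomial. From $\bar\nu=\psi(\nu)$ we get $\bar\psi(\psi(t))=t$, where $\bar\psi$ has the conjugate coefficients. Thus $\deg\psi=1$, and the infinite set $\{z:\bar z=\psi(z)\}$ is a line. It contains $\spec h(A)$ for generic $A$, and so for all admissible $A$. Replacing $h$ by an affine function of $h$, we may assume that this line is $\RR$. Then $f$ is real at infinitely many real points, so $f\in\RR[t]$.
\end{proof}

For the rest of this section, $h$ is noncomposite and real-eigenvalued of degree $d$. Let $a,b$ be nonzero of least degree with $ha=ah^*$ and $h^*b=bh$. The first equation is also solved by $a+a^*$ and $i(a-a^*)$, so we may take $a=a^*$. By Proposition~\ref{prop:degree},
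\begin{equation}\label{eq:phi}
ba=\phi(h^*),\qquad \deg\phi\le d-1,\qquad\deg a\le(d-1)^2 .
\end{equation}

\subsection{Eigenvectors without short relations}

Call a row vector $\ell$ \emph{free} at a tuple $Z$ if $\ell g(Z)\ne0$ for every nonzero $g\in R$ of degree less than $d$.

\begin{lem}\label{lem:freevec}
Let $A\in\cD_n$, and let $\mu$ be a simple eigenvalue of $h(A)$ such that $h-\mu$ is irreducible. Then there is some $C\in\cD_m$ with $\mu\notin\spec h(C)$ and the following property. Arbitrarily close to $A\oplus C$ there are tuples $A'\in\cD_{n+m}$ at which the eigenvalue of $h(A')$ near $\mu$ has a free left eigenvector.
\end{lem}

\begin{proof}
Put $f=h-\mu$ and let $\ell\ne0$ satisfy $\ell f(A)=0$. We first work with triangular tuples $Z=\left(\begin{smallmatrix}A&H\\0&C\end{smallmatrix}\right)$, where $f(C)$ is invertible. By~\eqref{eq:delta}, the left kernel of $f(Z)$ is spanned by $\big(\ell,\,-\ell\,\Delta f(A,C)[H]f(C)^{-1}\big)$. The product of this vector with $g(Z)$ has second block
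\[
\Gamma_{C,H}(g)=\ell\,\Delta g(A,C)[H]-\ell\,\Delta f(A,C)[H]\,f(C)^{-1}g(C).
\]
Suppose that $H_x=\xi\eta$ for one letter $x$, a column $\xi$ and a row $\eta$, and that the other entries of $H$ vanish. Then
\begin{equation}\label{eq:rankone}
\ell\,\Delta g(A,C)[H]=\eta\, g'(C),\qquad\text{where}\quad g'=\sum_{u,w}g_{uxw}\,\big(\ell u(A)\xi\big)\,w .
\end{equation}
We can fix $x$ and $\xi$ so that $f'\ne0$. Otherwise $\ell\,\Delta f(A,C)[H]$ would vanish for all $C$ and $H$. But for $H_x=A_xT-TC_x$ the sum in~\eqref{eq:delta} telescopes, and this expression equals $-\ell Tf(C)$, which is not always zero.

Let $g\ne0$ have degree less than $d$. We claim that $\left(\begin{smallmatrix}f&g\\f'&g'\end{smallmatrix}\right)$ is not a column times a row. If it were, we would have $f=u_1w_1$, $g=u_1w_2$ and $f'=u_2w_1$. Both $u_1$ and $w_1$ would then have degree less than $d$, contradicting the irreducibility of $f$. By Theorem~\ref{thm:free}(d), this matrix and $f$ are both invertible at some $C\in\cD_m$. So the Schur complement $g'(C)-f'(C)f(C)^{-1}g(C)$ is nonzero, and $\Gamma_{C,H}(g)\ne0$ for a suitable $\eta$.

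Thus the linear maps $\Gamma_{C,H}$ have no common kernel on the finite-dimensional space of polynomials of degree less than $d$. Finitely many of them suffice. Taking the direct sum of their $C$'s and concatenating their $H$'s gives one injective $\Gamma_{C,H}$. It stays injective when $H$ is replaced by $\varepsilon H$ with $\varepsilon\ne0$. Hence the left eigenvector is free at certain triangular tuples arbitrarily close to $A\oplus C$.

Since $\mu$ is a simple eigenvalue of $h(A\oplus C)$, the left eigenvector $\ell(Z)$ can be chosen holomorphically on a ball around $A\oplus C$. We have shown that some maximal minor of the map $g\mapsto\ell(Z)g(Z)$ is not identically zero there. It cannot vanish on a nonempty open subset of $\cD_{n+m}$.
\end{proof}

\subsection{The type of an eigenvalue}

For $A\in\cD_n$, consider the Hermitian form $[y,z]=z^*a(A)y$. Since $ha=ah^*$, the matrix $h(A)^*$ is self-adjoint for this form. Its eigenvalues are real, so its generalized eigenspaces are mutually orthogonal for the form.

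A simple eigenvalue of $h(A)$ with left eigenvector $\ell$ has \emph{positive type} if $\ell a(A)\ell^*>0$, and \emph{negative type} if $\ell a(A)\ell^*<0$. For generic $A$ of large prime size, the vectors $\ell^*$ are an orthogonal basis for a nondegenerate form, so every eigenvalue has a type.

Let $E_+$ and $E_-$ be the sets of real numbers that occur as eigenvalues of positive and negative type, for some $A\in\cD_n$ with $n\ge d$. Let $U_\pm$ be the interior of $E_\pm$. Near a given tuple, a simple eigenvalue varies continuously and keeps its type. It is not locally constant, by Lemma~\ref{lem:generic}, so its values fill a nondegenerate interval. Hence
\begin{equation}\label{eq:closure}
E_\pm\subseteq\overline{U_\pm}.
\end{equation}

\begin{lem}\label{lem:collision}
The sets $U_+$ and $U_-$ are disjoint.
\end{lem}

\begin{proof}
Suppose not. By Theorem~\ref{thm:free}(b), the open set $U_+\cap U_-$ contains a point to which Lemma~\ref{lem:freevec} applies. Adding the summand $C$ and perturbing slightly does not change the type. So we obtain $\mu\in U_-$ and a tuple $A$ at which $\mu$ has positive type and a free left eigenvector $\ell$. Choose $B$ at which the same $\mu$ has negative type, with left eigenvector $\ell'$.

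For arbitrary $H$ and small real $t$, the tuple
\[
Z_x(t)=\begin{pmatrix}A_x&tH_x\\ t(H_{x^*})^*&B_x\end{pmatrix}
\]
is admissible. Expand $h(Z(t))=h_0+th_1+\cdots$ and $a(Z(t))=a_0+ta_1+\cdots$. Let $\Phi=\left(\begin{smallmatrix}\ell&0\\0&\ell'\end{smallmatrix}\right)$, scaled so that $\Phi a_0\Phi^*=J=\diag(1,-1)$. Then $\Psi=a_0\Phi^*J$ satisfies $h_0\Psi=\mu\Psi$ and $\Phi\Psi=I$.

Since $ha$ is self-adjoint, the matrix
\[
\Phi(h_1a_0+h_0a_1)\Phi^*=\Phi h_1a_0\Phi^*+\mu\,\Phi a_1\Phi^*
\]
is Hermitian, and hence so is $\Phi h_1a_0\Phi^*$. The diagonal blocks of $h_1$ vanish. With $v=a(B)\ell'^*\ne0$ we therefore get
\[
\Phi h_1\Psi=\begin{pmatrix}0&\alpha\\\bar\alpha&0\end{pmatrix}J,\qquad \alpha=\ell\,\Delta h(A,B)[H]\,v .
\]
This matrix has eigenvalues $\pm i|\alpha|$. By Fact~\ref{fact:perturb}, $\alpha=0$ for every $H$.

Now let $u_0x$ be a word of length $d$ that occurs in $h$, with last letter $x$. As $\ell$ is free, there is a column $\xi$ with $\ell u_0(A)\xi=1$ and $\ell u(A)\xi=0$ for all other words $u$ of length less than $d$. Take $H_x=\xi v^*$, and let the other entries of $H$ vanish. Then~\eqref{eq:rankone} gives $\alpha=h_{u_0x}\|v\|^2\ne0$, a contradiction.
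\end{proof}

It remains to locate the points where the type changes.

\begin{lem}\label{lem:constant}
An open interval containing no root of $\phi$ meets at most one of $U_+$ and $U_-$.
\end{lem}

\begin{proof}
Suppose it meets both. After possibly changing the signs of $a$ and $b$, it contains open intervals $I_1\subseteq U_+$ and $I_2\subseteq U_-$ with $I_1$ to the left of $I_2$. Fix a large prime $n$. For $A\in\cD_n$ choose $\mu_i\in I_i\setminus\spec h(A)$. Let $S$ be the sum of the generalized eigenspaces of $h(A)^*$ for the eigenvalues in $(\mu_1,\mu_2)$.

The form $[\cdot,\cdot]$ is nondegenerate on $S$. Indeed, a vector of $S$ orthogonal to $S$ is orthogonal to the whole space, so it is killed by $a(A)$. By~\eqref{eq:phi} it is then killed by $\phi(h(A)^*)$, which is invertible on $S$. Counting with multiplicity, define
\[
N(A)=\#\{\text{eigenvalues of }h(A)\text{ below }\mu_1\}+\big(\text{positive index of }[\cdot,\cdot]\text{ on }S\big).
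\]
For fixed $\mu_1,\mu_2$ this is locally constant in $A$, as $S$ varies continuously.

For generic $A$, all eigenvalues in $I_1$ have positive type and all those in $I_2$ have negative type, by~\eqref{eq:closure} and Lemma~\ref{lem:collision}. So $N(A)$ does not depend on the choice of $\mu_1,\mu_2$. By density the same holds for all $A\in\cD_n$. Hence $N$ is constant on the connected set $\cD_n$.

When every $A_x$ is the identity, $h(A)$ and $a(A)$ are scalar, so $N\in\{0,n\}$. On the other hand, by taking a direct sum and perturbing we find a generic $A$ with eigenvalues in both $I_1$ and $I_2$. There $0<N(A)<n$, a contradiction.
\end{proof}

\section{Proof of the Main Theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
First let $s$ be any certificate for $p$. For generic $A$ of large size, $s(A)$ is positive definite, and $p(A)$ is similar to the Hermitian matrix
\[
s(A)^{-1/2}\,(ps)(A)\,s(A)^{-1/2}.
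\]
So $p$ is real-eigenvalued. By Theorem~\ref{thm:sos}, it is spectrally nonnegative if and only if $ps\in\Sigma$. It therefore remains to construct a certificate of the stated degree for a real-eigenvalued $p$.

Write $p=f(h)$ as in Lemma~\ref{lem:reduce}. Since $f$ is real, a certificate for $h$ is one for $p$. As $\deg h\le d$, we may assume $p=h$ when working over $\CC$. Take $a$, $\phi$ and $U_\pm$ from Section~\ref{sec:setup}. By Lemma~\ref{lem:constant}, we can give each component of $\RR\setminus\phi^{-1}(0)$ a sign, which is $+$ if it meets $U_+$ and $-$ if it meets $U_-$. Let $q(t)=\pm\prod(t-\lambda)$ realize these signs, where $\lambda$ runs over the roots at which the sign changes. Then $\deg q\le\deg\phi$. By~\eqref{eq:closure}, $q\ge0$ on $E_+$ and $q\le0$ on $E_-$.

Put $s=q(h)a$. This polynomial is nonzero and self-adjoint, and $hs=sh^*$. Let $A$ be generic of large prime size, and let $h(A)$ have eigenvalues $\mu_i$ and left eigenvectors $\ell_i$. Then
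\[
\ell_i\,s(A)\,\ell_j^*=q(\mu_i)\,\ell_i\,a(A)\,\ell_j^*
\]
is zero for $i\ne j$ and nonnegative for $i=j$. Thus $s(A)\succeq0$, and $s\in\Sigma$ by Theorem~\ref{thm:sos}. By~\eqref{eq:phi},
\[
\deg s\le d(d-1)+(d-1)^2=(d-1)(2d-1).
\]
Finally, if the original $p$ is real, conjugating the coefficients of $s$ gives another certificate $\bar s$. Then $s+\bar s$ is a real certificate. It is nonzero because both summands take positive semidefinite values.
\end{proof}

The following examples extend~\cite[Example~4.5]{Vol}, where a cubic needs an intertwiner of degree four.

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
Let $x$ be symmetric and $p=x\gamma(y)+y$, where $\gamma\in\RR[t]$ has degree $d-1$ and $\gamma(y)\in\Sigma$. Then $p^*\gamma(y)=\gamma(y)p$, so $p^*$ and $p$ are real-eigenvalued. Also $p$ is noncomposite, since it has degree one in $x$. If $s$ is a certificate for $p$, then $s\gamma(y)$ commutes with $p$. Hence $s\gamma(y)=F(p)$ with $0\ne F\in\CC[t]$, and
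\[
\deg s=d\deg F-(d-1).
\]
Setting $x=0$ shows that $\gamma$ divides $F$.

For positive $y$, take $\gamma(t)=\prod_{j=1}^{d-1}(t+j)$. Setting $y=0$ and letting $x$ range over $\RR$ shows that $F\ge0$ on $\RR$. So $\gamma^2$ divides $F$, and $\deg s\ge(d-1)(2d-1)$. For symmetric $y$ and odd $d$, take $\gamma(t)=t^{d-1}$ to get $\deg s\ge(d-1)^2$. For arbitrary variables, use $x+x^*$ and $y+y^*$ in place of $x$ and $y$. They are part of a free generating set, so the argument is unchanged.

Lastly, $p=x^2y^4+y^2$ is noncomposite because its leading word is not a proper power. As before, a certificate satisfies $sy^4=F(p)$, and setting $x=0$ gives $t^2\mid F$. So $\deg s\ge8$. If $p=\lambda+s_1s_2$, then $s_1$ would be a certificate of degree at most $6$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hom}]
Sufficiency is Fact~\ref{fact:product}. Conversely, let $p$ be homogeneous and real-eigenvalued of degree $d$. By scaling, the top homogeneous part of a certificate is again a certificate. Let $s$ be a homogeneous certificate of least degree, and apply Fact~\ref{fact:levi} to $ps=sp^*$.

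If $\deg s\le d$, then $p=sv$ and $p^*=vs$. So $v=v^*$, as required. Otherwise $s=pu=up^*$, and $s=s^*$ gives $u=u^*$. If $\deg u\ge d$, the same step gives $u=pu'=u'p^*$. Then $s=pu'p^*$, and $u'$ is a smaller certificate by Lemma~\ref{lem:generic} and Theorem~\ref{thm:sos}. This is impossible, so $\deg u<d$ and $p=uv$ with $v=v^*$. Now $s=uvu$ shows that $v\in\Sigma$.

In either case one factor is generically positive definite. If $p$ is spectrally nonnegative, the other is then generically positive semidefinite, and so lies in $\Sigma$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:words}]
Homogeneous factors of a word are scalar multiples of words. Setting all letters to $1$ shows that the scalars in Corollary~\ref{cor:hom} are positive. A self-adjoint word is $LL^*$ or $LxL^*$ with $x=x^*$. It lies in $\Sigma$ only if it is a square, since otherwise we can set $x=-1$ and all other letters to $1$. This proves the spectral statements.

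It remains to show that a word $w$ with nonnegative trace on real admissible tuples is spectrally nonnegative. A Schur polynomial in the eigenvalues of a real $n\times n$ matrix $M$ is the trace of the restriction $\pi(M)$ of $M^{\otimes m}$ to a subspace of $(\RR^n)^{\otimes m}$ that is invariant for all $M$. The map $\pi$ is multiplicative. In an orthonormal basis it respects transposes and positive semidefiniteness. Hence $\tr\pi(w(A))=\tr w(\pi(A))\ge0$ for real admissible $A$.

Write $\det(I+zw(A))=\sum_je_jz^j$. The minors of the Toeplitz matrix $(e_{j-i})$ are skew Schur polynomials in the eigenvalues, and thus nonnegative combinations of Schur polynomials~\cite[Chapter~I]{Mac}. So they are all nonnegative. By the theorem of Aissen, Schoenberg and Whitney~\cite{ASW}, a polynomial with constant term $1$ and this property has only negative real zeros. Therefore $\spec w(A)\subseteq[0,\infty)$.
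\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:decide}]
By Theorems~\ref{thm:main} and~\ref{thm:sos}, we may look for $s=\sum_x\sum_{u,v}G^x_{uv}\,uxv^*$. Here $x$ is $1$ or a positive variable, the words $u,v$ have length at most $(d-1)(2d-1)/2$, and $G^x\succeq0$. The normalization $\sum_x\tr G^x=1$ ensures $s\ne0$. The equation $ps=sp^*$ is linear in the $G^x$, and $ps\in\Sigma$ is expressed in the same way by a second family of matrices. Feasibility is decidable by Tarski's theorem.
\end{proof}

\section{Further Results: Fixed Dimension and Operators}

\subsection{Words in fixed dimension}

Theorem~\ref{thm:size} rests on the fact that characteristic polynomials in size four determine a word up to cyclic shift. We compare triple products of Fourier coefficients, in the spirit of the reconstruction of cyclic sequences from their correlations~\cite{GM,Peb}. Vanishing coefficients are the usual obstacle there. We avoid them by using one $2\times2$ block.

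Let $u=u_1\cdots u_k$ be a word. Suppose that $1$ is a simple eigenvalue of both $u(Z)$ and $u(Z')$. Choose left and right eigenvectors $\ell,r$ and $\ell',r'$ with $\ell r=\ell'r'=1$, and define the linear form
\[
\alpha_u(Z,Z')[H]=\ell\,\Delta u(Z,Z')[H]\,r' .
\]
We regard a $k$-th root of unity $\eta$ as the tuple of size one with all letters equal to $\eta$, and take its eigenvectors to be $1$. The next proof adapts the closed-gap argument behind the Borg--Hochstadt theorem on periodic Jacobi matrices~\cite{Hoc}.

\begin{lem}\label{lem:floquet}
If $u$ is not a proper power, there is a tuple $Z$ of size two such that $1$ is a simple eigenvalue of $u(Z)$, and $\alpha_u(Z,\eta)\ne0$ and $\alpha_u(\eta,Z)\ne0$ for all $k$-th roots of unity $\eta$.
\end{lem}

\begin{proof}\setcounter{claim}{0}
Choose distinct integers $c_x$ and put $Y_x=\left(\begin{smallmatrix}t-c_x&-1\\1&0\end{smallmatrix}\right)$. In a product of $e\ge1$ such matrices, the upper left entry is monic of degree $e$, the lower left entry is monic of degree $e-1$, and the others have degree less than $e$. Dividing the first of these by the second gives quotient $t-c_x$, where $Y_x$ is the first factor. So the product determines its factors.

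Write $Y_j=Y_{u_j}$ with indices modulo $k$, and put $M_j=Y_{j+1}\cdots Y_{j+k}$ and $M=M_0$. The polynomial $\Theta=\tr M$ is nonconstant, so $\Theta^2-4$ is not a square. Hence an eigenvalue $\lambda$ of $M$ generates a quadratic extension $K$ of $\QQb(t)$.

\begin{claim}
For every prime $m$ dividing $k$, the element $\lambda$ is not an $m$-th power in $K$.
\end{claim}

\begin{claimproof}
Suppose it is. Identifying $K$ with $\QQb(t)[M]$ and rescaling by a root of unity, we get a matrix $N$ over $\QQb(t)$ with $\det N=1$ and $N^m=\pm M$. Its trace $\tau$ is integral over $\QQb[t]$, and so is a polynomial. By the Cayley--Hamilton theorem, the traceless parts satisfy $M^\circ=gN^\circ$ for a polynomial $g$. Taking determinants gives $\Theta^2-4=g^2(\tau^2-4)$.

By Floquet theory~\cite[Chapter~7]{Tes}, $\Theta\mp2$ is the characteristic polynomial of the real symmetric operator $(\psi_j)\mapsto(\psi_{j-1}+c_{u_j}\psi_j+\psi_{j+1})$ on sequences with $\psi_{j+k}=\pm\psi_j$. Its eigenspace at $t_0$ is isomorphic to $\ker(M(t_0)\mp I)$. So the zeros of $\Theta^2-4$ are at most double, and $M^\circ$ vanishes at each double zero. Thus $g$ has simple zeros and divides $M^\circ$. It follows that $N$ has polynomial entries.

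Let $e=k/m$ and $B=Y_1\cdots Y_e$, so that $M_0B=BM_e$. As $t\to\infty$, each $M_j$ has a matrix of eigenvectors $E_j=I+O(1/t)$, with the eigenvalue of order $t^k$ first. The matrices $E_0^{-1}NE_0$ and $E_0^{-1}BE_e$ are diagonal of determinant one, and their upper left entries have modulus asymptotic to $|t|^e$. So the polynomial matrix $G=N^{-1}B$ is bounded at infinity, and its off-diagonal entries tend to zero. Hence $G$ is constant and diagonal. Comparing the lower left entries in $M_0G=GM_e$ shows that $G$ is scalar. Therefore $M_0=M_e$, and $u$ equals its shift by $e$. This makes $u$ a proper power, a contradiction.
\end{claimproof}

Since $K$ contains all roots of unity, the claim shows that every $k$-th root of $\lambda$ has degree $k$ over $K$~\cite[Chapter~VI, Theorem~9.1]{Lang}. Embed $K$ in $\CC$, choose $z$ with $z^k=\lambda$, and put $Z=Y/z$. Then $u(Z)$ has the distinct eigenvalues $1$ and $\lambda^{-2}$, and $\ell,r$ can be taken with entries in $K$. When all $H_x$ are equal, the two linear forms are given by the vectors
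\[
\eta^{-1}\sum_{j=1}^k(\eta z)^{1-j}\,\ell\,Y_1\cdots Y_{j-1}
\qquad\text{and}\qquad
\eta^{-1}\sum_{j=1}^k(\eta z)^{j-k}\,Y_{j+1}\cdots Y_k\,r .
\]
Each combines $k$ consecutive powers of $\eta z$ with nonzero coefficient vectors over $K$. So neither vanishes.
\end{proof}

\begin{prop}\label{prop:separate}
Let $u,v$ be words of length $k$, where $u$ is not a proper power. If $u$ and $v$ have the same characteristic polynomial at every tuple of size four, then $v$ is a cyclic shift of $u$.
\end{prop}

\begin{proof}
Padding with zeros gives the hypothesis in smaller sizes too. Let $m\in\{2,3\}$, and let $Z_1,\dots,Z_m$ have total size at most four, with $1$ a simple eigenvalue of each $u(Z_i)$. Perturb $\bigoplus Z_i$ by blocks $tH_i$ in the positions $(i,i+1)$, with indices modulo $m$. Fact~\ref{fact:perturb} with $\mu=1$ and $\theta=0$ applies to $u$ and $v$ with the same $\kappa$. It gives
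\begin{equation}\label{eq:cycle}
\prod_{i=1}^m\alpha_u(Z_i,Z_{i+1})[H_i]=\prod_{i=1}^m\alpha_v(Z_i,Z_{i+1})[H_i].
\end{equation}
Take $Z$ from Lemma~\ref{lem:floquet}. Applied to the pair $(Z,\eta)$, equation~\eqref{eq:cycle} yields a constant $c(\eta)\ne0$ with
\[
\alpha_v(Z,\eta)=c(\eta)\,\alpha_u(Z,\eta),\qquad \alpha_v(\eta,Z)=c(\eta)^{-1}\alpha_u(\eta,Z).
\]
For a $k$-th root of unity $\zeta$, define the linear form $F_u(\zeta)=\sum_j\zeta^{j-1}H_{u_j}$. Then $\alpha_u(\zeta\eta,\eta)=\eta^{-1}F_u(\zeta)$. Applying~\eqref{eq:cycle} to the triple $(Z,\zeta\eta,\eta)$ now gives
\[
F_u(\zeta)=\frac{c(\zeta\eta)}{c(\eta)}\,F_v(\zeta)\qquad\text{for all }\zeta,\eta .
\]
Those $\zeta$ for which this ratio is independent of $\eta$ form a subgroup. On it the ratio is a character, and so equals $\zeta^e$ for a fixed integer $e$. Off this subgroup we must have $F_u(\zeta)=F_v(\zeta)=0$. Hence $F_u(\zeta)=\zeta^eF_v(\zeta)$ for all $\zeta$, and Fourier inversion gives $u_{j+e}=v_j$ for all $j$.
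\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:size}]
Item~1 implies the others by Fact~\ref{fact:product}. Item~3 implies Item~2 by passing to real matrices of twice the size. Each of Items~2 and~4 implies that $w(A)$ has a real characteristic polynomial for all $A\in\cD_4$. For Item~4, apply the hypothesis to the exterior powers of $A$, which are admissible of size at most $6$, after padding them with zeros.

It follows that $w$ and $w^*$ have the same characteristic polynomial on $\cD_4$, and so on all tuples of size four. Write $w=u^m$, where $u$ is not a proper power. Near the tuple of identity matrices, the eigenvalues of $u$ and $u^*$ are the principal $m$-th roots of those of $w$ and $w^*$. So $u$ and $u^*$ have the same characteristic polynomial there, and hence everywhere.

By Proposition~\ref{prop:separate}, $u^*$ is a cyclic shift of $u$. Thus $w=w_1w_2$ with $w_2^*w_1^*=w^*=w_2w_1$. So $w_1$ and $w_2$ are self-adjoint. Every self-adjoint letter is a positive variable, so both are squares.
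\end{proof}

\subsection{Bounded operators}

\begin{proof}[Proof of Corollary~\ref{cor:op}]
Let $K$ be $\RR$ or $[0,\infty)$, according to the hypothesis. We may assume that $p$ is nonconstant, and write $p=f(h)$ as in Lemma~\ref{lem:reduce}. Let $s$ and $s'$ be certificates for $h$ and $h^*$. Then $ss'$ commutes with $h$, so
\[
ss'=F(h),\qquad (ps)s'=(fF)(h)
\]
for some nonzero $F\in\CC[t]$. Here $ps$ is self-adjoint, and it lies in $\Sigma$ if $K=[0,\infty)$. By Fact~\ref{fact:product} and the spectral mapping theorem, every $\nu\in\spec h(T)$ has $F(\nu)\ge0$ and $f(\nu)F(\nu)\in K$. Hence $\spec p(T)\subseteq K\cup E$, where the finite set $E=f(F^{-1}(0))$ does not depend on $T$.

Let $\lambda\in E\setminus K$. A small circle around $\lambda$ misses $\spec p(\tau T)$ for all $\tau\in[0,1]$. The associated Riesz projection is norm continuous in $\tau$, and it vanishes at $\tau=0$ because $p(0)\in K$. Nonzero projections have norm at least one, so it also vanishes at $\tau=1$. Thus $\lambda\notin\spec p(T)$.
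\end{proof}

\section{Conclusion and Open Questions}

Theorem~\ref{thm:main} answers the Main Question in full. The spectrally nonnegative polynomials are those that are quotients of two sums of Hermitian squares, and the denominator has bounded degree. When no positive variables are allowed, we have determined the worst-case degree only up to a factor of about two.

For words, two questions about dimension remain. We have not decided whether size three suffices in Theorem~\ref{thm:size}. Also, our trace argument in fixed size detects a nonzero imaginary part, and so does not apply to real matrices.

\begin{qu}
Is there an $n$ such that every word that is not a product of two squares has negative trace at some admissible real tuple of size $n$? Can one take $n=3$?
\end{qu}

\end{document}
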